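\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumitem,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\def\cP{\mathcal P}
\def\cY{\mathcal Y}
\def\cI{\mathcal I}
\def\cH{\mathcal H}
\def\cF{\mathcal F}
\def\bfi{\mathbf i}
\def\bfu{\mathbf u}
\def\bfv{\mathbf v}
\def\one{\mathbf 1}
\def\e{\varepsilon}
\def\sm{\setminus}

\begin{document}
\title{On $1$-factorizations of dense regular hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Keevash and Mycroft showed that space and divisibility barriers are the only obstructions to a perfect matching in a dense complex. We prove a counterpart for decompositions: for $k\ge3$, a large regular $k$-uniform hypergraph of any positive density, with order divisible by $k$, either decomposes into perfect matchings or is close to a divisibility barrier. Above density $4/9$ we give an exact necessary and sufficient condition for such a decomposition. In particular, degree $\frac12\binom{n-1}{k-1}+13k^3n^{k-2}$ suffices, which is best possible up to the coefficient of $n^{k-2}$. This is a hypergraph analogue of the $1$-factorization conjecture, and for large $n$ it extends Baranyai's theorem. The proof combines the lattice-based absorbing method with a new absorber for edge-colorings.
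\end{abstract}

\section{Introduction}

Two basic questions about matchings are whether a structure has a perfect matching, and whether all of its edges can be partitioned into perfect matchings. Such a partition is a \emph{$1$-factorization}, and it can exist only if the structure is regular.

For dense graphs both questions are well understood. The $1$-factorization conjecture (see Chetwynd and Hilton~\cite{CH}) asserts that a $D$-regular graph of even order $n$ has a $1$-factorization if $D\ge2\lceil n/4\rceil-1$. Perkovi\'c and Reed~\cite{PR} proved it asymptotically, and Csaba, K\"uhn, Lo, Osthus and Treglown~\cite{CKLOT} proved it for large $n$. At lower densities, K\"uhn and Osthus~\cite{KO} showed that robust expansion suffices.

For $k$-uniform hypergraphs (\emph{$k$-graphs}) the first question has a satisfactory answer in the dense case. Keevash and Mycroft~\cite{KM} proved that a dense complex has a perfect matching unless it is close to a space barrier or a divisibility barrier, and Han~\cite{Han} gave a regularity-free proof. The minimum degree thresholds are now known as well, following the proof of Feige's conjecture; see~\cite{MS} for an account.

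Much less is known about the second question. Baranyai's theorem~\cite{Bar} gives a $1$-factorization of the complete $k$-graph when $k\mid n$. Keevash's work on resolvable designs~\cite{Kee} covers regular $k$-graphs under strong quasirandomness-type hypotheses, which a degree condition near one half does not imply. Frieze and Krivelevich~\cite{FK} obtained approximate packings of perfect matchings in pseudorandom hypergraphs. Under a minimum codegree of $(1/2+\e)n$, approximate packings of Hamilton cycles and cycle factors were found by Ferber, Krivelevich and Sudakov~\cite{FKS} and by Joos, K\"uhn and Sch\"ulke~\cite{JKS}. To our knowledge, the degree that forces a $1$-factorization was not known, even asymptotically, for any $k\ge3$.

The goal of this paper is to determine this degree and to extend the Keevash--Mycroft theory to $1$-factorizations. The precise statements are in Section~2. For regular $k$-graphs of large order $n$ with $k\mid n$, they say the following.
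\begin{itemize}
\item At every positive density, divisibility barriers are the only obstructions (Theorem~\ref{thm:barrier}).
\item Above density $4/9$, one explicit parity condition is necessary and sufficient (Theorem~\ref{thm:exact}).
\item The degree threshold is $\frac12\binom{n-1}{k-1}+O(n^{k-2})$ (Corollary~\ref{cor:threshold}).
\end{itemize}
Only vertex degrees enter the hypotheses; no codegree condition is needed.

Our proof has two steps:
\begin{itemize}
\item[(1)] find edge-disjoint perfect matchings that cover almost all edges;
\item[(2)] absorb the remaining edges, about which only the degree sequence is known in advance.
\end{itemize}
For (1) we use a theorem of Ehard, Glock and Joos~\cite{EGJ}. For (2) we use the reachability of Lo and Markstr\"om~\cite{LM} and the lattice-based absorbing method of Han~\cite{Han17,Han} to simulate a $k$-set that may receive any color from a short list. The main new ingredient is Lemma~\ref{lem:template}. It assembles these simulated edges, using K\H{o}nig's theorem and Montgomery's robustly matchable graphs~\cite{Mon}, into one structure that completes every admissible partial coloring. The ideas of simulating edges by gadgets and of one efficient absorber for all leftovers also appear in the refined absorption of Delcourt and Postle~\cite{DP}.

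\section{The characterization theorems}

Throughout, $k\ge3$. We identify a $k$-graph $H$ with its edge set. We write $d_H$ for its vector of vertex degrees, $\Delta(H)$ for its maximum degree and $\chi'(H)$ for the least number of matchings that partition it. The indicator vector of $S$ is $\one_S$. Constants in a hierarchy $a\ll b\ll c$ are chosen from right to left, each sufficiently small in terms of those already chosen.

\subsection{The barriers that prevent a $1$-factorization}

We use the terminology of~\cite{KM}. Let $H$ have vertex set $V$ of size $n$, and let $\cP=(V_1,\dots,V_r)$ partition $V$. The \emph{index vector} of $S\subseteq V$ is $\bfi(S)=(|S\cap V_j|)_{j\in[r]}$. A \emph{$k$-vector} is a nonnegative integer vector with sum $k$. It is \emph{$\mu$-robust} if it is the index vector of at least $\mu n^k$ edges, and $L^\mu_\cP(H)$ is the lattice generated by the $\mu$-robust vectors. A \emph{transferral} is a difference $\bfu_i-\bfu_j$ of distinct unit vectors. If all edges have index vectors in a lattice that does not contain $\bfi(V)$, then $H$ has no perfect matching. This is a \emph{divisibility barrier}. The following version of the usual parity example is regular.

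\begin{construction}\label{con}
For infinitely many $n$ divisible by $k$, there is a regular $k$-graph of degree $\frac12\binom{n-1}{k-1}-O(n^{k-2})$ with no perfect matching.
\end{construction}

Indeed, let $|X|=n/2$ and take all $k$-sets $e$ with $|e\cap X|\equiv i\pmod 2$. All degrees are $\frac12\binom{n-1}{k-1}+O(n^{k-2})$, and there is no perfect matching if $|X|\not\equiv in/k\pmod2$. For even $k$, take $n/k$ odd and choose $i$ accordingly; this $k$-graph is regular by symmetry. For odd $k$, take $n/2$ odd and $i=0$, and let $\mathbb Z_{n/2}$ rotate $X$ and $V\sm X$ simultaneously. Deleting a full-length orbit of edges with $|e\cap X|=0$ or $k-1$ changes the difference between the degrees on the two sides by $k$ or $2-k$. These numbers are coprime and have opposite signs, so deleting $O(n^{k-2})$ orbits makes the $k$-graph regular.

Parity restricts $1$-factorizations in a second way. For $X\subseteq V$ and $i\in\{0,1\}$ put
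\[
F(X,i)=\{e\in H: |e\cap X|\not\equiv i \pmod 2\}.
\]
If $|X|\equiv in/k\pmod 2$, then every perfect matching has an even number of edges in $F(X,i)$. Call a set of edges \emph{pairable} if it can be partitioned into pairs, each consisting of two disjoint edges. Thus a $1$-factorization forces $F(X,i)$ to be pairable.

\subsection{The characterization theorems}

\begin{theorem}\label{thm:barrier}
Suppose that $1/n\ll\mu,\delta,1/k$. Let $H$ be a $D$-regular $k$-graph on $n$ vertices with $D\ge\delta\binom{n-1}{k-1}$. Then at least one of the following holds.
\begin{enumerate}[label=$(\roman*)$]
\item {\bf Factorization:} $\chi'(H)=\lceil |H|/\lfloor n/k\rfloor\rceil$. In particular, if $k\mid n$ then $H$ has a $1$-factorization.
\item {\bf Divisibility barrier:} there is a partition $\cP$ into at most $1/\delta$ parts, two of which have size at least $\delta^2n/k$, such that $L_\cP^\mu(H)$ contains no transferral.
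\end{enumerate}
\end{theorem}

If $\delta>1/2$ then $(ii)$ is impossible. So for large $n$, Baranyai's formula for the chromatic index holds for every regular $k$-graph of density at least $1/2+\e$.

\begin{theorem}\label{thm:exact}
Suppose that $1/n\ll\e,1/k$ and $k\mid n$. Let $H$ be a $D$-regular $k$-graph on $n$ vertices with $D\ge(4/9+\e)\binom{n-1}{k-1}$. Then $H$ has a $1$-factorization if and only if $F(X,i)$ is pairable whenever $|X|\equiv in/k\pmod2$. Moreover, it suffices to check those $X$ with $|X|,n-|X|\ge n/(6k)$.
\end{theorem}

\begin{corollary}\label{cor:threshold}
Suppose that $1/n\ll1/k$ and $k\mid n$. Every $D$-regular $k$-graph on $n$ vertices with $D\ge\frac12\binom{n-1}{k-1}+13k^3n^{k-2}$ has a $1$-factorization.
\end{corollary}

We also obtain a dense hypergraph version of K\H{o}nig's edge-coloring theorem.

\begin{corollary}\label{cor:partite}
Suppose that $1/m\ll\e,1/k$. Every regular $k$-partite $k$-graph with parts of size $m$ and degree at least $(1/2+\e)m^{k-1}$ has a $1$-factorization.
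\end{corollary}

\section{The main technical result}

Two vertices $u,v$ are \emph{$(\beta,t)$-reachable} if, for some $j\le t$, there are at least $\beta n^{jk-1}$ sets $T\subseteq V\sm\{u,v\}$ of size $jk-1$ such that $H[T\cup\{u\}]$ and $H[T\cup\{v\}]$ both have perfect matchings. A set is \emph{$(\beta,t)$-closed} if any two of its vertices are $(\beta,t)$-reachable.

We call $\cP$ \emph{$(\beta,t)$-good outside $Z$} if every $V_j\sm Z$ is $(\beta,t)$-closed and every coordinate is positive in some $\beta$-robust vector. If $Z=\emptyset$ we just say \emph{$(\beta,t)$-good}. A good partition has $|V_j|\ge\beta n$ for all $j$, so $r\le1/\beta$. We write $\Lambda=L_\cP^\beta(H)$, and call $\cP$ \emph{exact} if $\bfi(e)\in\Lambda$ for every edge $e$. There are only finitely many possible sets of robust vectors, so any constant that depends on this set is bounded in terms of $\beta$ and $k$.

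Goodness is stable in the following sense. Let $\xi\ll\beta,1/t,1/k$. Delete at most $\xi n$ vertices, and a set of at most $\xi n^k$ edges in which each vertex outside $Z$ has degree at most $\xi n^{k-1}$. Then the partition remains $(\beta/2,t)$-good outside $Z$. If all remaining edges have index vectors in $\Lambda$, then it is exact with the same lattice.

\begin{theorem}\label{thm:tech}
Suppose that $1/n\ll\mu\ll\beta,\delta,1/t,1/k$. Let $H$ be a $k$-graph on $n$ vertices with an exact partition that is $(\beta,t)$-good outside a set of at most $\mu n$ vertices. Let $(U_c)_{c\in C}$ be subsets of $V$ such that
\begin{enumerate}[label=$(\roman*)$]
\item each vertex $v$ lies in exactly $d_H(v)$ of the sets $U_c$;
\item $|V\sm U_c|\le\mu n$ and $\bfi(U_c)\in\Lambda$ for all $c\in C$;
\item each edge is contained in at least $\delta n^{k-1}$ of the sets $U_c$;
\item $|V\sm U_c|\le k$ for at least $\delta n^{k-1}$ elements $c\in C$.
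\end{enumerate}
Then $H$ decomposes into matchings $M_c$, $c\in C$, with $V(M_c)=U_c$.
\end{theorem}

We call the elements of $C$ \emph{colors}. The theorem follows from two lemmas.

\begin{lemma}[Packing Lemma]\label{lem:pack}
Suppose that $1/n\ll\mu\ll\eta,\beta,1/t,1/k$. Let $H$ be a $k$-graph on $n$ vertices with an exact $(\beta,t)$-good partition and all degrees within $\mu n^{k-1}$ of some number $D$. Let $|C|\le D-\eta n^{k-1}$, and let $(U_c)_{c\in C}$ satisfy $|V\sm U_c|\le\mu n$ and $\bfi(U_c)\in\Lambda$. Then $H$ contains edge-disjoint matchings with vertex sets $U_c$, $c\in C$.
\end{lemma}

\begin{lemma}[Absorbing Lemma]\label{lem:abs}
Suppose that $1/n\ll\eta\ll\gamma\ll\beta,1/t,1/k$. Let $H$ be a $k$-graph on $n$ vertices with an exact $(\beta,t)$-good partition. Let $L_0\subseteq H$ satisfy $\Delta(L_0)\le\eta n^{k-1}$, and let $w\colon V\to[0,\eta]$ have total weight at most $1$. Then there are $A\subseteq H\sm L_0$ with $\Delta(A)\le\gamma n^{k-1}$ and sets $O_1,\dots,O_q\subseteq V$, where $q\le\gamma n^{k-1}$, $|O_j|\le\gamma n$ and $w(O_j)\le\gamma$, with the following property. For every $L\subseteq H\sm A$ with $d_L=d_{L_0}$, the $k$-graph $A\cup L$ decomposes into matchings with vertex sets $O_1,\dots,O_q$.
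\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
Choose $\mu\ll\eta\ll\gamma\ll\beta,\delta,1/t,1/k$ and let $D=|C|$. By $(i)$, $(ii)$ and $(iv)$ we have $\delta n^{k-1}\le D\le n^{k-1}$. Let $Z$ consist of the given exceptional vertices and all vertices missed by more than $\sqrt\mu n^{k-1}$ sets $U_c$. Then $|Z|\le2\sqrt\mu n$. Put $V'=V\sm Z$ and $H'=H[V']$. All degrees of $H'$ are $D\pm3\sqrt\mu n^{k-1}$.

Let $L_0$ contain each edge of $H'$ independently with probability $\eta$. By Chernoff's bound we may assume that its degrees are $\eta D\pm\sqrt\mu n^{k-1}$. Let $C^*$ be the set of colors in $(iv)$, and for $v\in V'$ put
\[
w(v)=|\{c\in C^*:v\notin U_c\}|/(k|C^*|).
\]
Apply Lemma~\ref{lem:abs} to $H'$, $L_0$ and $w$. Taking $L=L_0$ shows that $\bfi(O_j)\in\Lambda$ and $\sum_j\one_{O_j}=d_A+d_{L_0}$. Since $w(O_j)\le\gamma$, we have $O_j\subseteq U_c$ for all but $k\gamma|C^*|$ colors $c\in C^*$. So we can choose distinct colors $c_1,\dots,c_q$ with $O_j\subseteq U_{c_j}$. Let $C_0$ be the set of these colors, and replace each $U_{c_j}$ by $U_{c_j}\sm O_j$.

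Next we properly color the edges that meet $Z$, so that edges of color $c$ lie inside $U_c$. No color can be used on more than $|Z|$ of these edges. An edge with two or more vertices in $Z$ meets at most $k|Z|n^{k-2}$ other such edges, so by $(iii)$ these edges can be colored greedily. Now treat the non-isolated vertices $z\in Z$ in turn. The number of uncolored edges at $z$ equals the number of colors $c$ with $z\in U_c$ that are not yet used at $z$, and this number is at least $\delta n^{k-1}/2$. Each such color is unavailable for at most $2\gamma n^{k-1}$ of these edges. Each such edge has at most $2k\gamma n^{k-1}$ unavailable colors, because its other vertices lie in $V'$. By Hall's theorem we can color these edges bijectively with these colors.

Let $U_c'\subseteq V'$ be the part of $U_c$ not yet covered in color $c$. Then $\bfi(U_c')\in\Lambda$ and
\begin{equation}\label{eq:deg}
\sum_{c\in C}\one_{U_c'}=d_{H'}-d_A-d_{L_0}.
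\end{equation}
For $c\in C_0$ we have $|V'\sm U_c'|\le2\gamma n$. So Lemma~\ref{lem:pack}, with $3\gamma$ and $\delta/2$ in place of $\mu$ and $\eta$, gives edge-disjoint matchings in $H'\sm A$ with vertex sets $U_c'$, $c\in C_0$. Delete them and $A$ from $H'$ to obtain $H''$. We have deleted at most $2\gamma n^{k-1}$ edges at each vertex, so the partition is still good and exact.

By \eqref{eq:deg}, $d_{H''}=\sum_{c\notin C_0}\one_{U_c'}+d_{L_0}$. Each vertex of $V'$ is missed by at most $3\sqrt\mu n^{k-1}$ of the sets in this sum, so all degrees of $H''$ are $|C\sm C_0|+\eta D\pm4\sqrt\mu n^{k-1}$. Also $|V'\sm U_c'|\le3k\sqrt\mu n$ for $c\notin C_0$. Lemma~\ref{lem:pack}, with $4k\sqrt\mu$ and $\eta\delta$ in place of $\mu$ and $\eta$, gives edge-disjoint matchings in $H''$ with vertex sets $U_c'$, $c\notin C_0$.

The remaining edges of $H''$ form a $k$-graph $L$ with $d_L=d_{L_0}$. Decompose $A\cup L$ into matchings with vertex sets $O_j$, and give the $j$-th matching color $c_j$.
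\end{proof}

It remains to prove Lemmas~\ref{lem:pack} and~\ref{lem:abs} and to deduce the results of Section~2.

\section{Proof of the Absorbing Lemma}

\subsection{Tools}

Let $S,S'$ be multisets of vertices with no vertex in common; their vertices are the \emph{roots}. An \emph{$(S,S')$-connector} consists of a set $T$ containing no root and edge sets $M,M'$ with
\[
d_M=\one_T+\one_S\quad\text{and}\quad d_{M'}=\one_T+\one_{S'},
\]
such that each of these edges has at most one vertex outside $T$.

Let $b>k$ be a prime and $S$ a nonempty set of roots. A \emph{$b$-switch for $S$} consists of a set $T$ disjoint from $S$ and edge-disjoint matchings $N_0,\dots,N_{b-1}$ with
\[
V(N_0)=T\cup S\quad\text{and}\quad V(N_1)=\dots=V(N_{b-1})=T,
\]
such that each edge of $N_0$ has at most one vertex in $S$ and at most one vertex in each edge of $N_1$.

We say that there are \emph{$\alpha$-many} connectors, or switches, if for some $a\le1/\alpha$ at least $\alpha n^a$ sets $T$ of size $a$ carry one. We fix one for each such $T$.

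\begin{lemma}\label{lem:con}
Suppose that $1/n\ll\alpha\ll\beta,1/t,1/s,1/b,1/k$. Let $\cP$ be $(\beta,t)$-good outside $Z$, where $|Z|\le\beta n/2$. Let $S\ne\emptyset$ and $S'$ be as above, avoid $Z$, and have size at most $s$.
\begin{enumerate}[label=$(\roman*)$]
\item If $\bfi(S)-\bfi(S')\in\Lambda$, then there are $\alpha$-many $(S,S')$-connectors.
\item If $S$ is a set and $\bfi(S)\in\Lambda$, then there are $\alpha$-many $b$-switches for $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
$(i)$ Write $\bfi(S)+\sum p_\bfv\bfv=\bfi(S')+\sum p'_\bfv\bfv$, where $\bfv$ ranges over the robust vectors and the coefficients are bounded nonnegative integers. Choose matchings $E$ and $E'$ with $p_\bfv$ and $p'_\bfv$ edges of index vector $\bfv$, respectively, disjoint from each other, from $Z$ and from the roots. Pair each element $u$ of $S\cup V(E)$ with an element $v$ of $S'\cup V(E')$ in the same part. For each pair choose a set $T_{uv}$ of new vertices such that $T_{uv}\cup\{u\}$ and $T_{uv}\cup\{v\}$ have perfect matchings $M_u$ and $M_v$. Then
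\[
T=V(E)\cup V(E')\cup\bigcup T_{uv},\qquad M=E'\cup\bigcup M_u,\qquad M'=E\cup\bigcup M_v
\]
form a connector. There are boundedly many steps, and in each a positive proportion of the sets of the relevant size can be chosen. Each $T$ arises in boundedly many ways, so $(i)$ follows.

$(ii)$ By $(i)$ with $S'=\emptyset$ and the pigeonhole principle, there are $\Omega(n^a)$ ordered $a$-tuples carrying the same labeled pattern $(M,M')$. By the supersaturated form of Erd\H{o}s's theorem on complete partite hypergraphs~\cite{Erd}, there are $\Omega(n^{ab})$ arrays $(x_{p,i})_{p\in[a],i\in\mathbb Z_b}$ of distinct vertices such that every $(x_{1,i_1},\dots,x_{a,i_a})$ is one of these tuples. Call $\{x_{p,i}:p\in[a]\}$ the $i$-th layer. Let $N_0$ consist of the copy of $M$ on $S$ and layer $0$, together with the copies of $M'$ on the other layers. For $j\neq0$, let $N_j$ consist of the edges
\[
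\{x_{p_1,i+j},x_{p_2,i+2j},\dots,x_{p_k,i+kj}\},\qquad i\in\mathbb Z_b,\quad \{p_1<\dots<p_k\}\in M'.
\]
Since $b>k$ is prime, each of these edges meets every layer at most once. Hence $N_0,\dots,N_{b-1}$ form a $b$-switch.
\end{proof}

We will use the following estimate repeatedly.
\begin{itemize}
\item[$(*)$] Let $Q$ be a set of at most $\xi n$ vertices and $F$ a set of edges with $\Delta(F)\le\xi n^{k-1}$. Among connectors or switches with given roots (at most $2s$ of them) and $|T|=a$, at most $(2s+2)\xi n^a$ have $T\cap Q\neq\emptyset$ or use an edge of $F$.
\end{itemize}
Indeed, an edge without a root lies in at most $n^{a-k}$ sets $T$, and an edge with one root determines $k-1$ vertices of $T$. These two bounds also show, via McDiarmid's inequality, that the number of connectors or switches surviving a random choice of edges deviates from its mean by $\Omega(n^a)$ with probability $e^{-\Omega(n)}$. The same holds for a random choice of vertices.

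\begin{lemma}\label{lem:greedy}
Suppose that $1/n\ll\eta\ll\xi,1/K,1/k$. Consider a sequence of tasks, each with a nonempty set of roots, such that each vertex is a root of at most $\eta n^{k-1}$ tasks. Suppose that, after any earlier choices and for any $Q,F$ as in $(*)$, the next task can be performed with at most $K$ edges outside $F$ whose non-root vertices avoid $Q$. Then all tasks can be performed edge-disjointly, using at most $\xi n^{k-1}$ edges at each vertex.
\end{lemma}

\begin{proof}
At each step let $F$ be the set of edges used so far, and let $Q$ be the set of vertices with $d_F\ge\xi n^{k-1}/2$. Since $|F|\le K\eta n^k$, we have $|Q|\le\xi n$. A vertex of $Q$ receives further edges only as a root. So every degree stays below $\xi n^{k-1}/2+K+K\eta n^{k-1}\le\xi n^{k-1}$.
\end{proof}

\subsection{Templates}

This subsection does not involve $H$. Fix a set $\cI$ of $k$-vectors in $\mathbb Z^r$ such that every coordinate is positive in one of them, and let $\Lambda$ be the lattice they generate. We work with abstract \emph{points}, each having a \emph{class} in $[r]$, so that sets of points have index vectors. A \emph{cell} is a pair (point, color). For a set $Y$ of cells, the \emph{row} $Y_x$ is $\{c:(x,c)\in Y\}$ and the \emph{column} $Y^c$ is $\{x:(x,c)\in Y\}$.

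A \emph{token} is a pair $(S,B)$, where $S$ is a $k$-set of points with $\bfi(S)\in\Lambda$ and $B$ is a nonempty list of colors. A \emph{template} is a multiset of tokens. It \emph{produces} $Y$ if one can choose $c\in B$ for each token so that the sets $S\times\{c\}$ partition $Y$. It is \emph{$K$-bounded} if all lists have size at most $K$ and each cell lies in $S\times B$ for at most $K$ tokens.

Let $X$ and $C$ be nonempty sets of points and colors. A family $\cY$ of subsets of $X\times C$ is \emph{$K$-realizable} if there are sets $\Omega\supseteq X$ and $C^+\supseteq C$ with $|\Omega|\le K|X|$ and $|C^+|\le K|C|$, a set $\Phi\subseteq(\Omega\times C^+)\sm(X\times C)$, and one $K$-bounded template on $\Omega\times C^+$ that produces $Y\cup\Phi$ for every $Y\in\cY$.

\begin{lemma}\label{lem:template}
There is $K=K(k,r)$ such that the following holds. Let $\cY$ be a nonempty family of subsets of $X\times C$. Suppose that $|Y_x|=|\tilde Y_x|$ and $\bfi(Y^c)-\bfi(\tilde Y^c)\in\Lambda$ for all $Y,\tilde Y\in\cY$, $x\in X$ and $c\in C$. Then $\cY$ is $K$-realizable.
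\end{lemma}

The proof uses the following result.

\begin{lemma}[Montgomery~\cite{Mon}]\label{lem:mon}
For every large $m$ there is a bipartite graph of maximum degree at most $100$ with parts $P_1\cup P_2$ and $Q_0$, where $|P_1|=|P_2|=2m$ and $|Q_0|=3m$, that has a perfect matching between $P_1\cup P'$ and $Q_0$ for every $m$-set $P'\subseteq P_2$.
\end{lemma}

Given a nonempty set $P_0$, take such a graph $\Gamma$ with $|P_0|\le m=O(|P_0|)$ and $P_0\subseteq P_2$, and put $P=P_1\cup P_2$. We call $\Gamma$ a \emph{router on $P_0$}. For each $p\le|P_0|$, let $F(p)$ consist of $P_1$ and $m-p$ fixed vertices of $P_2\sm P_0$. Then for every $Y\subseteq P_0$, $\Gamma$ has a perfect matching between $Y\cup F(|Y|)$ and $Q_0$. Add new vertices to $Q_0$ to obtain a set $Q$ with $|Q|=|P|$.

\begin{lemma}\label{lem:route}
Consider a nonempty family of sequences $(Y_1,\dots,Y_q)$ of subsets of $P_0$, all having the same sizes $|Y_j|$ and the same sum $\sum_j\one_{Y_j}$. There is a bipartite multigraph $G$ with parts $P$ and $Q$, in which each vertex has at most $103$ distinct neighbors, with the following property. For each sequence in the family, $G$ decomposes into $200q$ perfect matchings and $q$ matchings with vertex sets $Y_j\cup F(|Y_j|)\cup Q_0$, $j\in[q]$.
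\end{lemma}

\begin{proof}
Take $q$ copies of $\Gamma$, and remove from the $j$-th copy a matching with vertex set $Y_j\cup F(|Y_j|)\cup Q_0$. The degree vector $d$ of what remains does not depend on the sequence, and $0\le d\le100q$. The numbers $200q-d(x)$ have the same sum over $P$ as over $Q$. Split an interval of this length into subintervals of lengths $200q-d(x)$, once for $P$ and once for $Q$. Join $x\in P$ to $h\in Q$ with multiplicity equal to the length of the overlap of their intervals. All lengths lie in $[100q,200q]$, so each vertex gains at most three neighbors.

Let $G$ consist of these edges and the $q$ copies of $\Gamma$. After the $q$ matchings are removed, $G$ is $200q$-regular, and K\H{o}nig's theorem splits it into perfect matchings.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:template}]
All implicit constants depend only on $k$ and $r$. In Steps 1 and 2 we assume that all points of $X$ have the same class $j$, and that all members of $\cY$ have the same row sizes and the same column sizes.

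\emph{Step 1: at most $103$ colors.} Let $q=|C|\le103$. Apply Lemma~\ref{lem:route} with $P_0=X$ to the sequences of columns $(Y^c)_{c\in C}$. Regard the elements of $P\sm X$ as new points of class $j$. For each $h\in Q$ take a set $f_h$ of $k-1$ further new points with $\bfi(f_h)+\bfu_j\in\cI$. Let $C^+$ consist of $C$ and $200q$ new colors. For each edge $xh$ of $G$, with multiplicity, take the token $(\{x\}\cup f_h,C^+)$.

Given $Y$, decompose $G$ as in Lemma~\ref{lem:route}. Give color $c$ to the matching that corresponds to $Y^c$, and give the new colors to the perfect matchings. A new color then covers every point once. A color $c\in C$ covers $Y^c$, $F(|Y^c|)$ and the sets $f_h$ with $h\in Q_0$. So the template produces $Y\cup\Phi$ for a fixed $\Phi$, and it is $201q$-bounded. The number of new points of each class is $O(|X|)$ and depends only on $|X|$ and $j$.

\emph{Step 2: any number of colors.} Apply Lemma~\ref{lem:route} with $P_0=C$ to the sequences of rows $(Y_x)_{x\in X}$. Regard the elements of $P\sm C$ as new colors. Let $X^*$ consist of $X$ and $200|X|$ new points of class $j$. Given $Y$, index the matchings in the decomposition of $G$ by $X^*$, so that $x\in X$ receives the matching corresponding to $Y_x$. For $h\in Q$ let
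\[
Y(h)=\{(x,c):\text{the matching indexed by $x$ joins $c$ to $h$}\}\subseteq X^*\times N_G(h).
\]
The sets $Y(h)$ partition the union of $Y$ and a fixed set of cells outside $X\times C$. Each row of $Y(h)$ has size $0$ or $1$, independently of $Y$. The size of its column $c$ is the multiplicity of $ch$ in $G$. So Step 1 gives, for each $h$, a template that realizes all the possible sets $Y(h)$.

Let these templates use disjoint sets of new colors. To save points, split $Q$ into at most $103^2$ sets, each consisting of vertices with pairwise disjoint neighborhoods. Let templates from the same set share their new points, and let templates from different sets use disjoint new points. Then their fixed sets of cells are disjoint, and each color occurs in at most $103$ templates. Their union shows that $\cY$ is $O(1)$-realizable.

\emph{Step 3: the general case.} Fix $\tilde Y\in\cY$, and for $Y\in\cY$ put $\mathbf z_c=\bfi(Y^c)-\bfi(\tilde Y^c)\in\Lambda$. Since the row sizes agree, $\sum_c\mathbf z_c=0$. As $\Lambda$ is a free abelian group, there are homomorphisms $\lambda_\bfv\colon\Lambda\to\mathbb Z$ with $\mathbf z=\sum_{\bfv\in\cI}\lambda_\bfv(\mathbf z)\bfv$ for all $\mathbf z\in\Lambda$. Choose a positive integer $m=O(|X|)$ that bounds all $|\lambda_\bfv(\mathbf z_c)|$, for all $Y\in\cY$.

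For each $\bfv\in\cI$ take $2m$ disjoint $k$-sets of new points with index vector $\bfv$, arranged in a cycle. Let $X'$ be the set of all these points. Go through the colors $c$ in order, and for each $\bfv$ add the next $m-\lambda_\bfv(\mathbf z_c)$ sets on its cycle to column $c$. This extends $Y$ to $Y^+\subseteq(X\cup X')\times C$. Exactly $m|C|$ steps are taken around each cycle, so the row sizes of $Y^+$ do not depend on $Y$. Column $c$ of $Y^+$ has index vector $\bfi(\tilde Y^c)+m\sum_{\bfv\in\cI}\bfv$, which does not depend on $Y$ either. So we may apply Step 2 to each class separately, with disjoint new points and colors. This gives a template that produces the union of $Y^+$ and a fixed set.

It remains to produce $(X'\times C)\sm Y^+$. For each of the added $k$-sets $S$, the missing cells form a set $S\times C_S$, where $|C_S|$ does not depend on $Y$. Take a router $\Gamma$ on $C$ whose other vertices in $P$ are further new colors, and add the tokens $(S,N_\Gamma(h))$ for all $S$ and all $h\in Q_0$. They produce the sets $S\times(C_S\cup F(|C_S|))$. Altogether we produce $Y$, all of $X'\times C$, and a fixed set of other cells.
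\end{proof}

\subsection{Building the absorber}

We first use connectors to split the leftover into pieces with small vertex sets and predetermined degrees. We then absorb each piece by a template, replacing each token by a switch.

\begin{proof}[Proof of Lemma~\ref{lem:abs}]
Let $K$ be given by Lemma~\ref{lem:template} for the $\beta$-robust vectors, and fix a prime $b>\max\{k,K\}$. Let $\alpha$ be given by Lemma~\ref{lem:con} with $s=k$. We may assume that $\gamma\ll\alpha$. Choose $\eta\ll\alpha'\ll\tau\ll\theta\ll\gamma$.

\emph{Step 1: splitting.} Choose $W\subseteq V$ by including each vertex independently with probability $\theta$. By Markov's inequality and concentration, we may assume that $w(W)\le2\theta$, $|W|\le2\theta n$ and $|W\cap V_j|\ge\beta\theta n/2$ for all $j$. We may also assume that for all $S,S'$ as in Lemma~\ref{lem:con}$(i)$, at least a $\theta^{1/\alpha}/2$ proportion of the connectors have $T\subseteq W$.

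Greedily partition $V\sm W$ into sets $W_1,\dots,W_m$, where $m\le3/\theta$, each of size at most $2\theta n$ and weight at most $2\theta$. For each $J\subseteq[m]$ with $|J|\le k$ put $X_J=W\cup\bigcup_{i\in J}W_i$. Fix a map $\varphi\colon V\to W$ that preserves the parts of $\cP$, is the identity on $W$, and has fibers of size at most $4/(\beta\theta)$.

Choose disjoint $k$-graphs $R_J\subseteq H[X_J]\sm L_0$ at random. Independently for each edge $e\notin L_0$, put $e$ into at most one of them, each $R_J$ with $e\subseteq X_J$ being chosen with probability $\tau$. By $(*)$ and concentration we may assume that $\Delta(R_J)\le2\tau n^{k-1}$ and that the following holds. For all $J\ne J'$ and all $S,S'$ as above with roots in $X_J\cap X_{J'}$, there are $\alpha'$-many $(S,S')$-connectors with
\[
M\sm M'\subseteq R_J\quad\text{and}\quad M'\sm M\subseteq R_{J'}.
\]
Let $R=\bigcup_JR_J$.

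We claim that there are vectors $y_J$, with entries at most $3\tau n^{k-1}$, such that for every $L\subseteq H\sm R$ with $d_L=d_{L_0}$, the $k$-graph $R\cup L$ decomposes into $k$-graphs $G_J\subseteq H[X_J]$ with $d_{G_J}=y_J$.

Start with $G_J=R_J$, and add each $e\in L$ to $G_{J(e)}$, where $J(e)=\{i:e\cap W_i\neq\emptyset\}$. Given a connector as above, we may move $M\sm M'$ from $G_J$ to $G_{J'}$ and $M'\sm M$ in the opposite direction. This subtracts $\one_S-\one_{S'}$ from $d_{G_J}$ and adds it to $d_{G_{J'}}$. We call this \emph{sending} $\one_S-\one_{S'}$ from $J$ to $J'$. For each $e\in L$ we perform the following tasks, omitting those whose source and target coincide.
\begin{itemize}
\item For each $i$ and each $v\in e\cap W_i$, send $\one_v-\one_{\varphi(v)}$ from $J(e)$ to $\{i\}$.
\item Send $\sum_{v\in e}\one_{\varphi(v)}$ from $J(e)$ to $\emptyset$.
\end{itemize}
The required connectors exist because $\varphi$ preserves parts and $\cP$ is exact. Each vertex is a root of at most $\sqrt\eta n^{k-1}$ tasks. So by $(*)$ and Lemma~\ref{lem:greedy}, with $\eta\ll\xi\ll\alpha'$, we can perform all tasks with edge-disjoint connectors. The vectors sent from $J(e)$ on behalf of $e$ sum to $\one_e$. Hence in the end
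\[
d_{G_J}-d_{R_J}=
\begin{cases}
\sum_{v\in V}d_L(v)\one_{\varphi(v)}&\text{if }J=\emptyset,\\
\sum_{v\in W_i}d_L(v)(\one_v-\one_{\varphi(v)})&\text{if }J=\{i\},\\
0&\text{if }|J|\ge2.
\end{cases}
\]
This depends only on $d_L=d_{L_0}$, which proves the claim.

\emph{Step 2: templates.} For each $J$ take a set $C_J$ of $\lceil3k\tau n^{k-1}\rceil$ colors. Let $\cY_J$ be the family of all $Y\subseteq X_J\times C_J$ with $|Y_x|=y_J(x)$ for all $x$ and $\bfi(Y^c)\in\Lambda$ for all $c$. Any $G_J$ as in the claim can be properly colored with $C_J$ greedily. The cells $(x,c)$ such that $x$ is covered in color $c$ then form a member of $\cY_J$. Taking $L=L_0$ shows that $\cY_J\ne\emptyset$.

Apply Lemma~\ref{lem:template} to the complements of the members of $\cY_J$. We obtain a $K$-bounded template on some $\Omega_J\times C_J^+$, and a set $\Sigma_J\supseteq X_J\times C_J$, such that the template produces $\Sigma_J\sm Y$ for every $Y\in\cY_J$. Take the sets $C_J^+$ to be disjoint. In total there are at most $\sqrt\tau n^{k-1}$ colors.

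Call a vertex \emph{cheap} if its weight is at most $1/(\sqrt\theta n)$. All but $\sqrt\theta n$ vertices are cheap. Since $|\Omega_J|\le2(k+1)K\theta n$, we can identify the points of $\Omega_J\sm X_J$ with distinct cheap vertices outside $X_J$, sending points of class $j$ into $V_j$.

\emph{Step 3: switches.} For each token $(S,B)$ of each template $J$, we choose a $b$-switch $(T,N_0,\dots,N_{b-1})$ for $S$ that uses no edge of $R\cup L_0$. We require $T$ to consist of cheap vertices, to avoid $\Omega_J$, and to avoid the sets $T$ of all earlier tokens whose lists meet $B$. Each color lies in at most $K|\Omega_J|$ lists, so this excludes at most $2\sqrt\theta n$ vertices. Each vertex is a root of at most $K\sqrt\tau n^{k-1}$ tokens, and $\Delta(R\cup L_0)\le\sqrt\tau n^{k-1}$. So by Lemma~\ref{lem:con}, $(*)$ and Lemma~\ref{lem:greedy} with $\xi=\gamma/2$, these switches can be chosen edge-disjointly.

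Let $A$ consist of $R$ and, for every token $(S,B)$, the matchings $N_0,\dots,N_{|B|-1}$ of its switch. For $c\in C_J^+$, let $O_c$ be the union of the column $\Sigma_J^c$ and the sets $T$ of the tokens with $c\in B$. Then $\Delta(A)\le\gamma n^{k-1}$. The set $O_c$ lies in the union of $X_J$ and at most $K'\theta n$ cheap vertices, where $K'$ depends only on $K$, $\alpha$ and $k$. So $|O_c|\le\gamma n$ and $w(O_c)\le\gamma$.

Finally, let $L\subseteq H\sm A$ have $d_L=d_{L_0}$. Split $R\cup L$ into the $k$-graphs $G_J$ and color them as in Step 2, obtaining sets $Y_J\in\cY_J$. Let the template of $J$ produce $\Sigma_J\sm Y_J$. If a token $(S,B)$ chooses $c$, give its matching $N_0$ color $c$, and give $N_1,\dots,N_{|B|-1}$ the other colors of $B$, one each. This covers $T$ once in every color of $B$, and covers $S$ only in color $c$. Thus every edge of $A\cup L$ is colored, and each color $c$ forms a matching with vertex set $O_c$.
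\end{proof}

\section{Proof of the Packing Lemma}

We use the following special case of \cite[Theorem 1.3]{EGJ}, in which all weight functions take values in $\{0,1\}$.

\begin{theorem}[Ehard, Glock and Joos]\label{thm:egj}
Fix $\rho\in(0,1)$ and integers $p,m\ge2$, and let $\Delta\to\infty$. Let $\cH$ be a $p$-graph with maximum degree at most $\Delta$ and at most $\Delta^m$ edges, in which any two vertices lie in at most $\Delta^{1-\rho}$ edges. Consider at most $\Delta^m$ families $\cF$, each consisting of matchings of $\cH$ of a common size $\ell=\ell(\cF)\le m$. Suppose that for each $\cF$ and each $j\in[\ell]$, any $j$ edges lie together in at most $|\cF|/\Delta^{j+\rho}$ members of $\cF$. Then $\cH$ has a matching that contains $(1\pm o(1))|\cF|/\Delta^\ell$ members of each family $\cF$.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{lem:pack}]
By Dickson's lemma, $\Lambda$ has finitely many minimal nonzero nonnegative vectors. So there is $s=s(\beta,k)$ such that every vertex set with index vector in $\Lambda$ can be partitioned into \emph{basic} sets, meaning nonempty sets of size at most $s$ with index vector in $\Lambda$. Fix a prime $b>k$ and choose $\mu\ll\xi\ll\alpha\ll\eta,\beta,1/t,1/s,1/b$.

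Let $R$ contain each edge of $H$ independently with probability $\eta/2$, and put $\Delta=(1-\eta/2)D+2\mu n^{k-1}$. Then $\max\{|C|,\eta n^{k-1}/2\}\le\Delta\le n^{k-1}$. We may assume that all degrees of $H\sm R$ lie in $[\Delta-4\mu n^{k-1},\Delta]$. By Lemma~\ref{lem:con} and concentration, we may also assume that every basic set has $\alpha$-many $b$-switches with $N_0\subseteq R$ and $N_1\cap R=\emptyset$.

Define a $(k+1)$-graph $\cH$ whose vertices are the edges of $H\sm R$ and the pairs $(v,c)$ with $v\in U_c$. For each $c\in C$ and each $e\in H[U_c]\sm R$ it has the edge $[e,c]=\{e\}\cup(e\times\{c\})$. Its maximum degree is at most $\Delta$, and each $(v,c)$ has degree at least $\Delta-5\mu n^{k-1}$. Any two vertices lie in at most $n^{k-2}$ edges. Apply Theorem~\ref{thm:egj} with $\rho=1/(2k)$ to the following families.
\begin{itemize}
\item For each $c$: all single edges $[e,c]$.
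\item For each $v$ that lies in at least $\mu n^{k-1}$ sets $U_c$: all single edges $[e,c]$ with $v\in e$.
\item For each $c$ and each basic set $S$: all matchings $\{[e,c]:e\in N_1\}$, where $N_1$ comes from one of the above switches for $S$ with $T\subseteq U_c$.
\end{itemize}
The first two kinds of family have $\Omega(n\Delta)$ members. A family of the third kind, with $|T|=k\ell$, has at least $\alpha n^{k\ell}/2$ members, and any $j$ edges lie in at most $n^{k(\ell-j)}$ of them. So the hypotheses hold.

We obtain edge-disjoint matchings $M_c\subseteq H[U_c]\sm R$. Put $Y_c=U_c\sm V(M_c)$. By the first two kinds of family, $|Y_c|\le\sqrt\mu n$ and each vertex lies in at most $\sqrt\mu n^{k-1}$ sets $Y_c$. By the third, for each $c$ and each basic set $S$ there are at least $\alpha n^\ell/4$ switches for $S$ with $N_1\subseteq M_c$ and $N_0\subseteq R$, where $\ell=|N_1|$.

Since $\bfi(Y_c)\in\Lambda$, we can partition $Y_c$ into basic sets. For each such set $S$, our task is to choose one of these switches and to replace $N_1$ by $N_0$ in $M_c$. The matching $N_1$ must avoid the at most $\sqrt\mu n/\alpha$ edges already removed from $M_c$.

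We check the hypothesis of Lemma~\ref{lem:greedy}. Each switch is determined by the $\ell$-subset $N_1$ of $M_c$. So a forbidden vertex, or a forbidden edge of $M_c$, rules out at most $n^{\ell-1}$ switches. Recall that an edge of $N_0$ meets each edge of $N_1$ at most once. So an edge of $F$ lies in $N_0$ for at most $n^{\ell-k}$ switches if it has no root, and for at most $n^{\ell-k+1}$ switches if it has one. In total at most $(s+3)\xi n^\ell<\alpha n^\ell/4$ switches are ruled out. Hence all tasks can be performed edge-disjointly, and the resulting matchings have vertex sets $U_c$.
\end{proof}

\section{Proofs of the characterization theorems}

Corollary~\ref{cor:partite} is immediate from Theorem~\ref{thm:tech}, with $D$ sets $U_c=V$, where $D$ is the degree. Indeed, the links of two vertices in the same part share at least $2\e m^{k-1}$ sets, so the $k$ parts form an exact good partition.

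For the two theorems we consider a sequence of counterexamples with $n\to\infty$ and all other parameters fixed. Asymptotic notation refers to this sequence.

\subsection{Finding the partition}

We use the following lemma; see also \cite[Lemma 4.2]{Han}.

\begin{lemma}[Han and Treglown {\cite[Lemma 6.3]{HT}}]\label{lem:ht}
Suppose that $1/n\ll\beta\ll\alpha\ll\rho,1/k$. Let $H$ be a $k$-graph on $n$ vertices, and let $S\subseteq V$ be such that each vertex of $S$ is $(\alpha,1)$-reachable to at least $\rho n$ vertices of $S$. Then $S$ can be partitioned into $(\beta,2^{\lfloor1/\rho\rfloor-1})$-closed sets of size at least $(\rho-\alpha)n$.
\end{lemma}

\begin{lemma}\label{lem:part}
Consider a sequence of $D$-regular $k$-graphs $H$ with $D\ge\delta\binom{n-1}{k-1}$ and $n\to\infty$. After passing to a subsequence, there are constants $\beta,t,r$, a fixed set $\cI$ of $k$-vectors, and partitions $\cP=(V_1,\dots,V_r)$ with $|V_j|/n\to x_j>0$, such that the following hold.
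\begin{enumerate}[label=$(\roman*)$]
\item $\cP$ is $(\beta,t)$-good outside a set $Z$ of size $o(n)$, and $\cI$ is the set of $\beta$-robust vectors.
\item All but $o(n^k)$ edges have index vectors in $\cI$, and $\Lambda$ contains no transferral.
\item If $\mathbf b$ has the multinomial distribution with $k-1$ trials and probabilities $x_1,\dots,x_r$, then $\mathbb P(\mathbf b+\bfu_j\in\cI)\ge\delta$ for every $j$.
\item $r\le1/\delta$, and if $r\ge2$ then two of the $x_j$ exceed $\delta^2/k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a $(k-1)$-set $f$, let $\deg(f)$ be the number of edges containing it. Pass to a subsequence along which the law of $\deg(f)/n$, for a uniformly random $f$, converges weakly. Choose $\rho>0$ such that the limit law gives mass less than $\delta/4$ to $(0,\rho]$. Then there is $\zeta=o(1)$ such that at most $\frac\delta3\binom n{k-1}$ sets $f$ satisfy $\zeta n<\deg(f)\le\rho n$.

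Let $Z$ be the set of vertices whose link contains at least $D/3$ sets $f$ with $\deg(f)\le\zeta n$. Then $|Z|D/3\le\zeta n^k$, so $|Z|=o(n)$. The link of any $v\notin Z$ contains at least $D/4$ sets $f$ with $\deg(f)>\rho n$. By averaging, at least $\rho n/3$ other vertices have at least $\rho D/8$ of these sets in their links, and at least $\rho n/4$ of those vertices lie outside $Z$. So Lemma~\ref{lem:ht} partitions $V\sm Z$ into closed sets of linear size. Add $Z$ to the first of them.

Pass to a subsequence along which the number of parts is constant, and the relative sizes of the parts and the densities of edges of each index vector converge. Let $\cI$ be the set of vectors with positive limiting density. Each part has linear size and so meets $\Omega(n^k)$ edges. Hence $(i)$ and the first statement of $(ii)$ hold for some constants $\beta,t$.

If $\Lambda$ contains $\bfu_i-\bfu_j$, then Lemma~\ref{lem:con}$(i)$, applied to single vertices, shows that $(V_i\cup V_j)\sm Z$ is closed, with new constants. We then merge these two parts and repeat. After boundedly many merges, $(ii)$ holds.

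Averaging the degree over $V_j$ gives $(iii)$. The $r$ events in $(iii)$ are disjoint, as $\Lambda$ has no transferral, so $r\le1/\delta$. Suppose that $r\ge2$ and $x_1$ is largest. If $1-x_1<\delta/k$, then $\mathbb P(\mathbf b=(k-1)\bfu_1)>1-\delta$. This forces $(k-1)\bfu_1+\bfu_j\in\cI$ for every $j$, which gives a transferral. So $1-x_1\ge\delta/k$, and some $j\ne1$ has $x_j\ge\delta/(k(r-1))>\delta^2/k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:barrier}]
Apply Lemma~\ref{lem:part} to a sequence of counterexamples. For large $n$ we have $L_\cP^\mu(H)\subseteq\Lambda$. So if $r\ge2$, then $\cP$ is a divisibility barrier.

Suppose that $r=1$, so that $\Lambda=k\mathbb Z$ and $\cP$ is exact. Let $q=\lceil|H|/\lfloor n/k\rfloor\rceil$. Clearly $\chi'(H)\ge q$, and $0\le q-D=O(n^{k-2})$. Write $|H|=m_1+\dots+m_q$, where fewer than $n/k$ terms equal $\lfloor n/k\rfloor-1$ and the others equal $\lfloor n/k\rfloor$. Arrange $V$ in a cycle, and let the sets $V\sm U_c$ be consecutive intervals of lengths $n-km_c$. These lengths sum to $n(q-D)$, so each vertex is missed by exactly $q-D$ sets $U_c$. Theorem~\ref{thm:tech} now gives $\chi'(H)=q$. In both cases we have a contradiction.
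\end{proof}

\subsection{The parity barrier}

We need one more standard result, due to Pippenger and Spencer~\cite{PS} (see also Kahn~\cite{Kahn}): every $k$-graph $F$ on $n$ vertices satisfies
\begin{equation}\label{eq:ps}
\chi'(F)\le\Delta(F)+o(n^{k-1}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
We proved necessity in Section~2. For sufficiency, apply Lemma~\ref{lem:part} with $\delta=4/9+\e$ to a sequence of counterexamples. Then $r\le2$. The case $r=1$ was dealt with above, so $r=2$ and $x_1,x_2>1/(6k)$. We may assume that $x_1\le1/2$.

Let $J$ be the set of first coordinates of the vectors in $\cI$, and let $g$ be the greatest common divisor of the differences of elements of $J$. Since $\Lambda$ has no transferral, $g\ne1$. We claim that $g=2$. Otherwise, distinct elements of $J$ differ by at least $3$. Let $B$ be binomial with parameters $k-1$ and $x_1$, and put $a_j=\mathbb P(B=j)$. For all $j\ge1$,
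\begin{equation}\label{eq:bin}
a_j\le\tfrac12a_{j-1}+2a_{j+1}\quad\text{and}\quad a_j\le2a_{j-1}+\tfrac12a_{j+1}.
\end{equation}
This follows from $a_j^2\le4a_{j-1}a_{j+1}$ for $j\le k-2$, and from $a_{k-1}\le a_{k-2}/2$. By Lemma~\ref{lem:part}$(iii)$, both $p=\mathbb P(B\in J)$ and $p'=\mathbb P(B+1\in J)$ are at least $\delta$. If $0\notin J$, sum the first inequality of \eqref{eq:bin} over $j\in J$ to get $p\le p'/2+2(1-p-p')$. If $0\in J$, then $1\notin J$, and summing the second over $j\geq 1$ with $j+1\in J$ gives $p'\le p/2+2(1-p-p')$. Either inequality implies $\delta\le4/9$, a contradiction.

Thus $g=2$, and there is $i\in\{0,1\}$ such that $\bfi(U)\in\Lambda$ if and only if $k$ divides $|U|$ and $|U\cap V_1|\equiv i|U|/k\pmod2$. Moreover, $|F(V_1,i)|=o(n^k)$. So the set $Z'$ of vertices with degree more than $D/4$ in $F(V_1,i)$ has size $o(n)$. Redistribute $Z'$ between the two parts so as to minimize $|F(V_1,i)|$. Call the resulting first part $X$, and put $F=F(X,i)$. Moving a vertex to the other part changes membership in $F$ for all $D$ edges through it, so vertices of $Z'$ have degree at most $D/2$ in $F$. The other vertices have degree at most $D/4+o(D)$. Hence
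\[
|F|=o(n^k)\quad\text{and}\quad\Delta(F)\le D/2.
\]

Choose $\zeta=o(1)$ with $\zeta\ge1/\log n$ and $|F|\le\zeta^2n^k$. Call a vertex \emph{heavy} if its degree in $F$ is at least $\zeta n^{k-1}$; there are $o(n)$ heavy vertices. Call a matching \emph{small} if it has $O(\zeta n)$ edges, and \emph{odd} or \emph{even} according to its size. By \eqref{eq:ps} and splitting large matchings, any $F'\subseteq F$ decomposes into at most $\Delta(F')+o(D)$ small matchings. A small matching that avoids a vertex $v$ meets only $o(D)$ edges through $v$. Put $\sigma=|X|-in/k$.

\begin{claim}\label{cl}
There are edge-disjoint small matchings $M_1,\dots,M_D$, possibly empty, whose union consists of $F$ and $o(D)$ other edges, such that
\begin{enumerate}[label=$(\alph*)$]
\item $|M_c\cap F|\equiv\sigma\pmod2$ for every $c$;
\item at least $D/(20k)$ of the $M_c$ have at most one edge;
\item every edge outside their union is disjoint from $V(M_c)$ for at least $D/(30k)$ indices $c$.
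\end{enumerate}
\end{claim}

Assume the claim. Delete these matchings from $H$, and put $U_c=V\sm V(M_c)$. The partition $(X,V\sm X)$ is now exact with lattice $\Lambda$. It is good outside the union of $Z$, $Z'$ and the heavy vertices. By $(a)$ we have $\bfi(U_c)\in\Lambda$. So Theorem~\ref{thm:tech} extends $M_1,\dots,M_D$ to a $1$-factorization of $H$, a contradiction.

It remains to prove the claim. Let $u$ and $v$ be vertices with the largest and second largest degrees $d_u\ge d_v$ in $F$. Call an edge \emph{special} if it contains $u$ and a heavy vertex other than $u$. There are $o(D)$ special edges.

\emph{Case 1: $\sigma$ is even.} By hypothesis $F$ is pairable; fix a pairing. It suffices to partition $F$ into at most $0.95D$ small even matchings, since the remaining $M_c$ can then be empty. If $|F|\le1.9D$, use the pairs. If $d_u\le D/(10k)$, color the pairs greedily with at most $D/5$ colors, so that pairs of the same color are vertex-disjoint, and split the large color classes.

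Otherwise, use each pair containing a special edge as a matching of its own. Among the remaining edges of $F$, let $F_u$ consist of those containing $u$, and let $F'$ consist of the others. Then $|F_u|=d_u-o(D)$, $|F'|\ge1.3D$ and $|F'|\equiv|F_u|\pmod2$. Partition $F'$ into at most $|F_u|+o(D)$ small matchings. Let $\omega$ be the number of odd ones, so that $\omega\equiv|F_u|\pmod2$. We now arrange that $\omega=|F_u|$.

While $\omega<|F_u|$, split a single edge off a nonempty even matching. If there is none, split two single edges off an odd matching of size at least three. Each step increases $\omega$ by two, and we finish with at most $\frac32|F_u|+o(D)\le0.76D$ matchings.

If instead $\omega>|F_u|$, then $\omega-|F_u|=o(D)$ and only $o(D)$ matchings are even. We repeatedly decrease $\omega$ by two, as follows. Suppose that some odd matching has two edges. At most $k^2n^{k-2}$ edges meet both, so one of them is disjoint from an edge of another odd matching. Move these two disjoint edges to a new matching. Suppose instead that all odd matchings are single edges. Then the $o(D)$ even matchings contain at least $0.7D$ edges, so one of them has more than $2k$ edges. Move one of its edges into each of two odd matchings. In the end there are at most $|F_u|+o(D)$ matchings.

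Now each odd matching meets $o(D)$ edges of $F_u$. Each edge of $F_u$ meets $o(D)$ odd matchings, since it is not special. By Hall's theorem we can add the edges of $F_u$ to the odd matchings, one to each. This completes Case 1.

\emph{Case 2: $\sigma$ is odd.} The hypothesis now applies to $X\triangle\{u\}$. So
\[
F^*=F(X\triangle\{u\},i)=\{e\in H\sm F:u\in e\}\cup\{e\in F:u\notin e\}
\]
is pairable; fix a pairing. Each of the $D-d_u$ edges of the first kind is paired with one of the $|F|-d_u$ edges of the second kind. Hence $|F|\ge D$, and $|F|\equiv D\pmod2$. We will use the following remark. If $m\le|F_1|$ and $m\equiv|F_1|\pmod 2$, then a partition of $F_1$ into at most $m$ odd matchings can be refined to one with exactly $m$, by splitting off two single edges at a time.

Suppose first that $d_u\le D/(10k)$. Partition $F$ into at most $d_u+o(D)$ small matchings, and split one edge off each even one. This gives at most $D/4$ odd matchings, which we refine to exactly $D$. At least $3D/4$ of these are single edges, and every edge meets at most $D/10$ of them. So the claim holds.

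Now let $d_u>D/(10k)$. Let $E$ be the set of special edges outside $F$. Use each edge of $E$, together with its partner in $F^*$, as one of the matchings. Let $F_1$ consist of the edges of $F$ not yet used, and put $D_1=D-|E|$. We will partition $F_1$ into at most $D_1$ small odd matchings, at least $D/(20k)$ of which are single edges through $u$. After refining, this gives $(a)$ and $(b)$. It also gives $(c)$. Indeed, an edge avoiding $u$ meets only $o(D)$ of these single edges. An unused edge through $u$ is not special, so it meets at most $D/2+o(D)$ of the matchings.

If $d_v\le D/5$, use the edges of $F_1$ through $u$ as single edges. Partition the other edges into at most $2D/5+o(D)$ small odd matchings, as before. The total is less than $D_1$.

So suppose that $d_v>D/5$. Then $v$ is heavy. Split $F_1$ into $F_u,F_v,F_{uv},F'$ according to which of $u,v$ an edge contains, and put
\[
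z=|F_u|+|F_v|+|F_{uv}|-D_1.
\]
Since $d_u,d_v\le D/2$, we have $z\le|E|=o(D)$. In the pairing of $F^*$, each edge of $F_v$ is paired either with an edge of $F'$ or with one of the $D_1-d_u$ edges of the first kind outside $E$. As $d_u=|F_u|+|F_{uv}|$, this shows that $z\le|F'|$.

Let $z^+=\max\{z,0\}$. Partition $F'$ into at most $d_v+o(D)$ small matchings, at least $z^+$ of which are single edges. Let $\omega\ge z^+$ be the number of odd matchings, and put $h=\lceil(\omega+z^+)/2\rceil\le\omega$. Add an edge of $F_u$ and an edge of $F_v$ to each of $h$ odd matchings. Add one edge to each even matching, taken alternately from $F_u$ and $F_v$. This uses at most $d_v/2+o(D)$ edges from each of $F_u$ and $F_v$, and both have size at least $d_v-o(D)$. So it can be done greedily. Use all other edges of $F_u\cup F_v\cup F_{uv}$ as single edges. All matchings are now odd, and their number is $D_1+z+\omega-2h\le D_1$. At least $D/10-o(D)$ of them are single edges through $u$. This proves Claim~\ref{cl} and the theorem.
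\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
Suppose that $H$ has no $1$-factorization. By Theorem~\ref{thm:exact}, some $F=F(X,i)$ with $|X|\equiv in/k\pmod2$ and $|X|,n-|X|\ge n/(6k)$ is not pairable. Summing $|e\cap X|$ over all edges shows that $|F|\equiv D(|X|-in/k)\equiv0\pmod2$. Each edge meets at most $kD$ edges, including itself. So Dirac's theorem, applied to the graph of disjoint pairs in $F$, gives $|F|<2kD$.

By averaging, there are $u\in X$ and $v\notin X$ whose degrees in $F$ are at most $12k^3D/n\le12k^3n^{k-2}$. A $(k-1)$-set avoiding $u$ and $v$ forms an edge of $H\sm F$ with at most one of them. Hence
\[
2D\le\binom{n-2}{k-1}+2\binom{n-2}{k-2}+24k^3n^{k-2}<\binom{n-1}{k-1}+26k^3n^{k-2},
\]
a contradiction.
\end{proof}

\section{Concluding Remarks}

Space barriers do not appear in Theorem~\ref{thm:barrier}, because a regular $k$-graph always has a perfect fractional matching. This is why the threshold in Corollary~\ref{cor:threshold} is $1/2$ for every $k$. Without regularity, even one perfect matching requires vertex degree density $1-(1-1/k)^{k-1}$.

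The constant $4/9$ is the density at which lattices other than the parity lattice first occur for $k=3$. If $|X|=n/3$, then the triples with exactly one vertex in $X$ form a regular $3$-graph of density $4/9+o(1)$. Theorem~\ref{thm:tech} applies to arbitrary lattices, so what is missing at lower densities is an analogue of Claim~\ref{cl}. It would be interesting to know whether, for every $\delta>0$ and $k\ge3$, one can decide in polynomial time if a regular $k$-graph of density at least $\delta$ has a $1$-factorization.

Finally, like the proof in~\cite{Han}, our proof uses neither the hypergraph regularity method nor a blow-up lemma.

\end{document}
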